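\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,bm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{natbib,paralist}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathscr{A}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{\bf Phase Analysis for Perturbations of the\\ One-Dimensional Voter Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{Itheorem}{Informal Theorem}
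\newtheorem*{OP}{Open Problem}
\newtheorem{remark}[stat]{Remark}
\newtheorem{example}[stat]{Example}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We study spin systems on $\Z$ with flip rates
\[
	c(x,\eta)=\sum_{z}p(z)\bm{1}_{\{\eta(x+z)\neq\eta(x)\}}+h(x,\eta).
\]
The sum is the rate of a symmetric finite-range voter model, and $h$ is a finite-range perturbation that leaves the two constant configurations absorbing. No symmetry, monotonicity, or duality is assumed of $h$.

We prove that for every sufficiently small $h$: (i) The invariant measures form the line segment between the two absorbing states, so that the types cannot coexist; (ii) The interface between the types is tight; and (iii) Either one type invades the other at linear speed, or neither can invade and the system clusters. This settles the coexistence and interface problems for arbitrary weak finite-range perturbations, among them the Neuhauser--Pacala model with unequal parameters and spatial games under weak selection. The proof adapts a random walk argument of \citet{KKMS}.\\

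\noindent{\it Keywords:} Voter model perturbations; invariant measures; interface tightness; annihilating Brownian motions.\\

\noindent{\it AMS 2020 subject classification:} Primary: 60K35, Secondary: 82C22, 92D25.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a symmetric probability distribution on $\Z$ with finite support, and let $\{\eta_t\}_{t\ge0}$ be the spin system on $\{0,1\}^\Z$ in which site $x$ changes its type at rate
\begin{equation}\label{eq:rates}
	c(x,\eta)=\sum_{z}p(z)\bm{1}_{\{\eta(x+z)\neq\eta(x)\}}+h(x,\eta).
\end{equation}
When $h=0$ this is the voter model. Its invariant measures are the mixtures of the point masses at the constant configurations $\bm 0$ and $\bm 1$. This paper is about the large-time behavior of the system when $h$ is small but fixed. We ask only that $h$ be translation invariant, have finite range, and vanish at $\bm0$ and $\bm1$. Precise hypotheses appear in \S\ref{sec:main}.

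\begin{Itheorem}{\it
If $h$ is small enough, then:
\begin{compactenum}
	\item Every invariant measure is a mixture of $\delta_{\bm0}$ and $\delta_{\bm1}$;
	\item The boundary between a half-line of ones and a half-line of zeros has tight width; and
	\item Exactly one of three things happens: the ones take over, the zeros take over, or finite islands of either type die out and the system clusters.
\end{compactenum}}
\end{Itheorem}

In two or more dimensions an arbitrarily small perturbation can produce coexistence \citep{CP07,CMP10}, and in three or more there is a general theory \citep{CDP13}. In one dimension the opposite has been expected, on the strength of simulations and of the analysis of \citet{CT96}. Published proofs concern models with a special structure, such as the voter model itself \citep{CD95}, certain threshold models \citep{ALM92}, and the biased voter model in which selection and resampling use the same kernel \citep{SSY19}. \citet[Question Q4]{SS08} asked when noncoexistence holds under heterozygosity selection. \citet{Swart13} records that for the Neuhauser--Pacala, affine, and rebellious voter models, neither noncoexistence nor interface tightness was known at any nonzero strength of selection. \citet[\S1.4]{SSY19} pose the interface problem for those models, and also for selection with a kernel of its own. Scaling limits in which $h$ tends to zero are known \citep{NRS17}, but they do not describe a fixed system at large times.

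The models in these questions are either symmetric in the two types or monotone. A general $h$ is neither, and that case is our main concern. An asymmetry gives the two kinds of boundary different velocities, and its effect grows with the scale of observation. The effect can also cancel, at values of $h$ that no symmetry locates, and then the system has to be controlled on all scales. Our proof treats these situations together. It runs forward in time, and uses no duality or comparison theorem for the perturbed system.

The main idea comes from the random walk argument of \citet[\S5]{KKMS}, which has an antecedent in \citet{Mueller91}. They observe the infimum of the solution to a stochastic reaction-diffusion equation whenever it has changed by a fixed factor, restart from the least favorable profile of that size, and compare the successive levels with a biased random walk. We do the same with the size of a group of boundaries. Three Brownian particles avoid one another with probability of order $K^{-3}$ while their distances grow by the factor $K$, and the time that this takes grows only by the factor $K^2$. This familiar heuristic reason for stability will give the excursions of our chain of levels a finite mean duration.

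In \citet{KKMS} the one-step estimate is the same on every level, because their equation is comparable to a linear one near zero. Here the estimate on one level must be deduced from the estimates on all lower levels, and that induction occupies most of the paper. The repair of arbitrary damage, one scale at a time, is in the spirit of \citet{Gacs01}.

We end this section with some notation. A configuration is identified with the step function that equals $\eta(x)$ on $[x-\frac12,x+\frac12)$. Its points of discontinuity are called \emph{kinks}, and $\partial\eta$ denotes the set of them. A kink has \emph{orientation} $+$ if there are ones immediately to its left, and orientation $-$ otherwise. A \emph{cluster} is a configuration with finitely many kinks. It is \emph{odd} or \emph{even} according to their number, and this parity is conserved. A cluster is \emph{resolved} if it has at most one kink. A \emph{scale} is a power of two. The letter $B$ denotes standard Brownian motion, and $C$ denotes a positive constant that may change from line to line.

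\section{The Main Results}\label{sec:main}

\subsection{Hypotheses on the Kernel}

Fix an integer $R\ge1$ and a symmetric probability distribution $p$ on $\{\pm1,\ldots,\pm R\}$ with $p(1)>0$. The support of $p$ may be a proper subset of this set. Let $\sigma^2:=\sum_zz^2p(z)$.

\subsection{Hypotheses on the Flip Rates}

We assume the following about the rates \eqref{eq:rates}:
\begin{compactenum}
	\item[\bf (R1)] $c(x,\eta)$ is a nonnegative function of $(\eta(x-R),\ldots,\eta(x+R))$, the same for all $x$; and
	\item[\bf (R2)] This function vanishes when all of its arguments are equal.
\end{compactenum}
The size of the perturbation is $\eps(c):=\max_\eta|h(0,\eta)|$.

\subsection{The Main Results}

\begin{theorem}\label{th:inv}
There exists $\eps_0=\eps_0(p,R)>0$ such that the following hold whenever $\eps(c)\le\eps_0$:
\begin{compactenum}
	\item The invariant probability measures are exactly $(1-a)\delta_{\bm0}+a\delta_{\bm1}$, for $0\le a\le1$; and
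	\item If $\eta_0$ has exactly one kink, then the diameters of $\partial\eta_t$, $t\ge0$, form a tight family.
\end{compactenum}
\end{theorem}

The second theorem describes the possible phases.

\begin{theorem}\label{th:phases}
If $\eps(c)\le\eps_0$, then exactly one of the following holds:
\begin{compactenum}
	\item {\rm (Neutral phase).}
	\begin{compactenum}
		\item Every even cluster reaches $\bm0$ or $\bm1$ in finite time, almost surely;
		\item $\sup_{\eta_0}\P\{\eta_t(0)\neq\eta_t(1)\}\to0$ as $t\to\infty$; and
		\item There exists $u\in\R$ with the following property. Start from a single kink of either orientation. Then the leftmost and rightmost kinks, centered by $ut$ and rescaled diffusively, converge jointly to one Brownian motion.
	\end{compactenum}
	\item {\rm (The ones take over).}
	\begin{compactenum}
		\item There exist $\alpha<\beta$ and $C>0$ such that, whenever $\eta_0=1$ on $[-d,d]$,
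		\begin{equation}\label{eq:cone}
			\P\left\{\eta_t=1\text{ on }[\alpha t,\beta t]\text{ for all }t\ge0\right\}\ge1-C\e^{-d/C};
		\end{equation}
		\item If the law of $\eta_0$ is translation invariant and does not charge $\bm0$, then $\eta_t$ converges in law to $\bm1$.
	\end{compactenum}
	\item {\rm (The zeros take over).} Part 2 holds with the two types exchanged.
\end{compactenum}
The rates that satisfy 2, and those that satisfy 3, form relatively open subsets of $\{c:\eps(c)\le\eps_0\}$.
\end{theorem}

\begin{remark}
Every continuous path of such rates from phase 2 to phase 3 meets the neutral phase, so that phase is not confined to symmetric models. If the rates are symmetric in the two types, then phases 2 and 3 are impossible and the system is neutral.
\end{remark}

\begin{example}
Let $f_i$ denote the $p$-weighted frequency of type $i$ around a site. In the model of \citet{NP99} with equal fecundities, a zero flips at rate $f_1(f_0+\alpha_0f_1)$ and a one flips at rate $f_0(f_1+\alpha_1f_0)$. Our theorems apply for all $(\alpha_0,\alpha_1)$ in a neighborhood of $(1,1)$, and they allow slightly unequal fecundities as well. They also apply to two-strategy games with birth-death or death-birth updating \citep{OHLN06}, for every payoff matrix, once selection is weak enough. The same is true of the finite-range models in the questions quoted above.
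\end{example}

The proof does not give a numerical value for $\eps_0$, nor does it decide which phase contains a given asymmetric model. It also relies on {\bf (R2)}, which suggests the following question.

\begin{OP}
Suppose that {\bf (R2)} is replaced by the assumption that all rates are strictly positive. Is the system ergodic whenever $\eps(c)$ is small, no matter how small its least rate is?
\end{OP}

In Section \ref{sec:good} we define good scales and state the key estimate, Proposition \ref{pr:key}. Its proof takes up Sections \ref{sec:step} and \ref{sec:walk}. Both theorems are proved in Section \ref{sec:proofs}. The appendix contains the facts that we need about annihilating Brownian motions.

\section{Good Scales}\label{sec:good}

\subsection{Locality}

From now on $\eps(c)\le p(1)/2$. Thus all rates are less than $2$, and a site that differs from a nearest neighbor flips at rate at least $p(1)/2$. Attach to each site a Poisson clock of rate $2$, whose rings carry independent marks that are uniform on $[0,2]$. The site flips when the mark is less than its current rate. This constructs the process from all initial configurations at once. We use three standard consequences of {\bf (R1)} and {\bf (R2)}.

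\begin{compactenum}
	\item[\bf (L1)] A new kink appears within distance $R$ of an old one. Moreover, there exists $V=V(R)$ such that, except with probability $C\e^{-(t+d)/C}$, no chronological sequence of rings with steps of length at most $R$ starts on one side of a given point and gets to distance $Vt+d$ on the other side by time $t$.
	\item[\bf (L2)] Cut $\eta_0$ at a point that is not a kink, and extend each half by its value at that point. The kinks of $\eta_t$ are those of the two resulting processes, until these come within distance $4R$ of each other. Up to that time the two processes use different clocks, and may be taken to be independent.
	\item[\bf (L3)] Two processes that agree on an interval continue to agree there for as long as neither has a kink in the subintervals of length $4R$ at its ends.
\end{compactenum}

We will observe the process in moving frames. To work \emph{in frame $u$} means to replace $\eta_t$ by $\eta_t(\,\cdot+ut)$. Properties {\bf (L2)} and {\bf (L3)} hold in every frame. A statement about all initial configurations includes all of their real translates. Such a statement can therefore be applied at any stopping time and around any point.

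\subsection{Facts about the voter model}

The following are known when $h=0$.
\begin{compactenum}
	\item[\bf (V1)] The probability of a kink at a given point at time $t$ is at most $Ct^{-1/2}$, uniformly in $\eta_0$. So is the probability that the individual initially at a given site has descendants at time $t$.
	\item[\bf (V2)] The process that starts from a single kink is positive recurrent modulo translations \citep{CD95}.
	\item[\bf (V3)] The leftmost and rightmost kinks of that process, rescaled diffusively, converge jointly in law and locally uniformly to the same process $\sigma B$ \citep{NRS05,BMSV06}.
\end{compactenum}
Property {\bf (V1)} follows from duality \citep[Chapter V]{Liggett85}, because two walks from neighboring sites avoid each other up to time $t$ with probability $O(t^{-1/2})$.

\subsection{The choice of constants}\label{subsec:const}

The following constants depend only on $(p,R)$. They are chosen in the order listed.
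\begin{compactenum}
	\item $L$ is so large that
	\begin{equation}\label{eq:L}
		\P\Big\{\sup_{t\le1}(\sigma B_t+2t)\ge L-2\Big\}\le\tfrac18.
	\end{equation}
	\item The scale $K$ and the number $b\in(0,1)$ come from Lemma \ref{lem:three}.
	\item $\lambda$ is a negative power of two. Put
	\[
		\delta:=\lambda/4,\qquad m:=\log_2(4/\delta),\qquad\gamma:=(L+1)\lambda m\lceil\log_2(4m/\delta)\rceil.
	\]
	We take $\lambda$ so small that
	\begin{equation}\label{eq:lambda}
		\delta\le\tfrac14K^{-5/2}\qquad\text{and}\qquad\gamma+2m\lambda^2+C_0\sqrt\delta\le b/8,
	\end{equation}
	where $C_0=C_0(\sigma,L)$ is the constant in \eqref{eq:drift} below.
	\item $A:=\lceil8C_1/\delta\rceil$. Here $C_1$ is such that, for all $w,r\ge1$, the number $C_1w$ bounds two expectations. One is the mean number of kinks of the voter model in $[-wr,wr]$ at time $r^2$. The other is the mean number of annihilating Brownian particles at a time in $[\frac12,1]$, when they start in $[-2w,2w]$. See {\bf (V1)} and Lemma \ref{lem:density}.
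	\item $W$ is a large integer, and $N:=2AW/\lambda$. Finitely many lower bounds on $W$ are imposed in Section \ref{sec:step}, the main one being \eqref{eq:W}.
	\item $\kappa>0$ is so small that $N\sup_{x\in\R,\,t\ge1/2}\P\{|x+\sigma B_t|\le2\kappa\}\le\frac14$.
\end{compactenum}

\subsection{The key estimate}

Start from a single kink at the origin with orientation $\pm$, in frame $0$. Let $v_r^\pm r^2$ be the smallest median of the position of the leftmost kink at time $r^2$. Define
\[
	I_r:=\left\{u\in\R:\ |u-v_r^+|\le b/r\ \text{ and }\ |u-v_r^-|\le b/r\right\}.
\]
These are the frames in which both kinds of kink have little drift on scale $r$.

\begin{definition}
The scale $r$ is \emph{good} if
\begin{equation}\label{eq:vel}
	|v_r^\pm-v_{r/2}^\pm|\le b/r,
\end{equation}
and the following hold in every frame $u\in I_{r/2}$, for all initial configurations of the stated form.
\begin{compactenum}
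	\item[\bf (G1)] Start from a cluster with kinks in $[-r,r]$. Stop at time $K^2r^2$, or when a kink leaves $[-Kr/2,Kr/2]$ if that happens first. The probability that the cluster has not been resolved by then is at most $K^{-5/2}$ if it is odd, and at most $\frac12$ if it is even.
	\item[\bf (G2)] If there is initially no kink in $(0,\infty)$, then with probability at least $\frac12$ no kink visits $[Lr,\infty)$ by time $r^2$. The mirror image of this statement also holds.
	\item[\bf (G3)] With probability at least $1-\delta$, the kinks in $[-Wr,Wr]$ at time $r^2$ can be covered by $AW$ intervals of length $r^{9/10}$.
	\item[\bf (G4)] With probability at least $\frac12$, there is no kink in $[-\kappa r,\kappa r]$ at time $r^2$.
	\item[\bf (G5)] Suppose there is initially no kink in $(-\infty,0)$. Let $Z$ be the leftmost kink at time $r^2$, with $Z:=\infty$ if there is none. Then
	\[
		\E[Z\wedge Wr]\ge(v_r^\circ-u)r^2-br/2,
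	\]
	where $\circ$ is the orientation that the leftmost kink must have. The mirror image, which bounds the rightmost kink from above, also holds.
\end{compactenum}
\end{definition}

Inequality \eqref{eq:vel} shows that
\begin{equation}\label{eq:nested}
	I_r\subset I_{r/2}\qquad\text{whenever $r$ is good.}
\end{equation}

\begin{proposition}\label{pr:key}
There exist a scale $\ell\ge4R$ and a number $\eps_0>0$ with the following property. Suppose $\eps(c)\le\eps_0$, and let $r_*\le\infty$ be the first scale $r\ge\ell$ with $I_r=\varnothing$. Then $0\in I_\ell\cap I_{\ell/2}$, and every finite scale in $[\ell,r_*]$ is good.
\end{proposition}

The neutral phase will correspond to $r_*=\infty$. We record two consequences of {\bf (G2)} for later use.

\begin{lemma}\label{lem:edge}
Suppose {\bf (G2)} holds at a scale $r\ge4R$ in some frame. Then, in that frame:
\begin{compactenum}
	\item Kinks penetrate a distance $k(L+1)r$ into an initially kink-free half-line by time $r^2$ with probability at most $2^{-k}$, for every integer $k\ge1$; and
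	\item If $[-Mr,Mr]$ is initially free of kinks, then $[-r,r]$ stays free of kinks up to time $r^2$, except with probability $8\cdot2^{-M/(L+1)}$.
\end{compactenum}
\end{lemma}

\begin{proof}
When a kink first visits $[Lr,\infty)$, there is no kink beyond $(L+1)r$, by {\bf (L1)}. Part 1 follows from this and the strong Markov property. For part 2, cut the configuration at the origin, apply part 1 to both halves, and use {\bf (L2)}.
\end{proof}

\section{From One Scale to the Next}\label{sec:step}

We will prove Proposition \ref{pr:key} by taking a limit along a sequence of counterexamples. In this section we consider rates $c_n$, scales $r_n\to\infty$, and frames $u_n$ that belong to the interval $I_{r_n/2}$ of $c_n$. We work in frame $u_n$. Unless lattice units are specified, space is measured in units of $r_n$ and time in units of $r_n^2$. The index $n$ is usually suppressed.

\begin{definition}
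The sequence $(c_n,r_n,u_n)$ is \emph{Brownian} if it has the following properties.
\begin{compactenum}
	\item[\bf (B1)] Start from any clusters whose kinks lie within $o(1)$ of the origin. Then the time of resolution, and the greatest distance of a kink from the origin until that time, tend to zero in probability.
	\item[\bf (B2)] There exist $\mu^\pm\in\R$ such that, from a single kink at the origin with orientation $\pm$, the two extreme kinks converge jointly in law and locally uniformly to the same process $\sigma B_t+\mu^\pm t$. For every bounded sequence $t_n$, their distance at time $t_n$ is at most $r_n^{9/10}$ lattice units with probability tending to one.
	\item[\bf (B3)] For every fixed negative power of two $\theta$, properties {\bf (G2)} and {\bf (G3)} hold at scale $\theta r_n$ in frame $u_n$ for all large $n$.
\end{compactenum}
\end{definition}

\begin{proposition}\label{pr:step}
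Along a Brownian sequence, \eqref{eq:vel} and {\bf (G1)}--{\bf (G5)} hold at scale $r_n$ in frame $u_n$ for all large $n$.
\end{proposition}

Apply {\bf (B2)} at times $1$ and $\frac14$ and take medians to see that
\begin{equation}\label{eq:medians}
	r_n(v_{r_n}^\pm-u_n)\to\mu^\pm\qquad\text{and}\qquad r_n(v_{r_n/2}^\pm-u_n)\to\mu^\pm.
\end{equation}
This proves \eqref{eq:vel}, and shows that $|\mu^\pm|\le2b$. The rest of the proof rests on three lemmas. Throughout, $\cA$ denotes the system of annihilating Brownian motions with drifts $\mu^\pm$ that is described in the appendix.

\subsection{Finitely many narrow groups}

Consider clusters whose kinks lie in a fixed bounded interval and can be covered by $N$ intervals of length $o(1)$. Along a subsequence the kinks gather at points $x_1<\cdots<x_k$, where $k\le N$. We may assume that the parity of the group near each point, and the type at $-\infty$, do not depend on $n$.

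\begin{lemma}\label{lem:ABM}
Start $\cA$ from those points $x_i$ that carry an odd group. There is a coupling under which, for every fixed $t>0$ and with probability tending to one:
\begin{compactenum}
	\item Up to time $t$, all kinks stay within $o(1)$ of the smallest interval that contains $x_1,\ldots,x_k$ and the paths of $\cA$ up to time $t$; and
	\item At time $t$ the kinks form one group for each particle of $\cA_t$. Each group lies within $o(1)$ of its particle and has diameter at most $r_n^{9/10}$ lattice units.
\end{compactenum}
\end{lemma}

\begin{proof}
Let each initial group evolve as a separate cluster, with independent clocks. By {\bf (B1)} the even groups vanish and the odd groups become single kinks, within time and distance $o(1)$. By {\bf (B2)} the odd groups then converge to independent Brownian motions with the required drifts. We may assume that this convergence is almost sure.

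By {\bf (L2)}, the union of the groups is a version of the process until two of them come within $4R$ lattice units. Brownian paths cross immediately after they meet, so this time converges to the first collision time of $\cA$. Almost surely only two particles take part in that collision. Replace the two groups by their union, which is an even cluster of diameter $o(1)$, and give it fresh clocks. By {\bf (B1)} it vanishes within time and distance $o(1)$, and hence before it meets another group. The other groups continue along their original trajectories.

We repeat this at most $N/2$ times. Almost surely there is no collision at time $t$. The groups that are present at that time have never been altered, so the bound on their diameters follows from {\bf (B2)}.
\end{proof}

The lemma applies to an arbitrary sequence of initial clusters. The bounds that we deduce from it are therefore uniform over such clusters, and can be used conditionally at a stopping time.

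\subsection{Arbitrary initial configurations}

Let $S$ be the first of the times $\lambda^2,2\lambda^2,\ldots,m\lambda^2$ at which the kinks in $[-2W,2W]$ can be covered by $N$ intervals of $r_n^{9/10}$ lattice units each.

\begin{lemma}\label{lem:clean}
For all large $n$ and every initial configuration, $S$ exists with probability at least $1-\delta/4$. If a half-line is initially free of kinks, then with probability at least $1-\delta/4$ no kink penetrates it by more than $\gamma$ up to time $m\lambda^2$.
\end{lemma}

\begin{proof}
Divide $[-2W,2W]$ into $2/\lambda$ intervals of length $2W\lambda$, and apply {\bf (G3)} at scale $\lambda r_n$ to each of them. Whatever the past, an attempt fails with probability at most $2\delta/\lambda=\frac12$. All $m$ attempts fail with probability at most $2^{-m}=\delta/4$. For the second assertion, apply part 1 of Lemma \ref{lem:edge} at scale $\lambda r_n$ to each of the $m$ periods, with $k=\lceil\log_2(4m/\delta)\rceil$.
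\end{proof}

Nothing is known at time $S$ about the configuration outside $[-2W,2W]$. The next lemma shows that this part does not influence the center.

\begin{lemma}\label{lem:shield}
Suppose the kinks of $\eta_0$ in $[-2W,2W]$ can be covered by $N$ intervals of length $o(1)$. Let $\tilde\eta_0$ agree with $\eta_0$ on that interval and have no other kinks. Then, with the same clocks and marks,
\[
	\liminf_{n\to\infty}\P\left\{\eta_t=\tilde\eta_t\text{ on }[-W-1,W+1]\text{ for all }t\le1\right\}\ge1-\delta/4.
\]
\end{lemma}

\begin{proof}
Let $g$ be the negative power of two with $N\le g^{-2}<4N$, and divide $[0,1]$ into steps that begin at the times $t_i:=ig^2$. Let $M:=C\log(N/\delta)$, where $C=C(\sigma,L)$ is large. Since $N$ is proportional to $W$, we can require that
\begin{equation}\label{eq:W}
	12M\sqrt N<W-1.
\end{equation}

Put $a_0:=-2W$. Given $a_i$, examine the consecutive intervals of length $2Mg$ to the right of $a_i$. Let $J_i$ be the first one that contains no kink of $\tilde\eta_{t_i}$. Let $k_i$ be the number of intervals that were skipped, and let $a_{i+1}$ be the right endpoint of $J_i$. Thus
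\[
	a_{i+1}-a_i=2Mg(1+k_i).
\]
Define $a_i'$ and $J_i'$ in the same way, starting from $2W$ and moving to the left.

We first bound the advance of the $a_i$. Apply Lemma \ref{lem:ABM} to $\tilde\eta$. Except with probability $\delta/8$, no particle of $\cA$ moves by more than $Mg$ from one time $t_i$ to the next. Assume this is so. A skipped interval lies within $o(1)$ of a particle or, when $i=0$, of one of the points $x_j$. Each of these accounts for at most two skipped intervals in a given step.

A particle that is counted in step $i$ lies to the left of $a_{i+1}-2Mg+o(1)$ at time $t_i$. In each later step it advances by at most $Mg$, while $a_j$ advances by at least $2Mg$. Hence it is never counted again, and $\sum_ik_i\le2N$. The total advance is then at most
\[
	2Mg\,(g^{-2}+2N)\le12M\sqrt N.
\]
The same holds for the $a_i'$. By \eqref{eq:W}, all of the intervals $[a_i,a_i']$ contain $[-W-1,W+1]$.

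Now suppose that the two processes agree on $[a_i,a_i']$ at time $t_i$, and that $J_i$ and $J_i'$ lie in that interval. Neither process has a kink in $J_i\cup J_i'$ at that time. Apply part 2 of Lemma \ref{lem:edge} at scale $gr_n$. Except with conditional probability $32\cdot2^{-M/(L+1)}$, both processes keep the central parts of $J_i$ and $J_i'$ free of kinks throughout the step. By {\bf (L3)} they then agree on $[a_{i+1},a_{i+1}']$ throughout the step. There are fewer than $4N$ steps, so these exceptions have total probability at most $\delta/8$ by our choice of $M$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:step}}

Take an arbitrary sequence of initial configurations of the form required in each property. It suffices to show that the desired inequality is strict in the limit. At time $S$ we form $\tilde\eta$ as in Lemma \ref{lem:shield}, and couple it with $\cA$ by Lemma \ref{lem:ABM}. By \eqref{eq:lambda}, $S\le\frac12$ and $\gamma\le\frac12$.

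\emph{Proof of {\bf (G1)}.} By Lemma \ref{lem:clean}, except with probability $3\delta/4$, the time $S$ exists and all kinks stay in $[-2,2]$ until then. In that case $\tilde\eta=\eta$. Apply Lemma \ref{lem:three}. Except with further probability $K^{-5/2}/2$ for an odd cluster, or $\frac14$ for an even one, $\cA$ stays in $[-K/4,K/4]$ for time $K^{11/6}$ and ends with at most one particle. The remaining kinks, if any, then form a group of diameter $o(1)$, which is resolved by {\bf (B1)}. The total time is less than $K^2$. The bound on $\delta$ in \eqref{eq:lambda} completes the proof.

\emph{Proof of {\bf (G2)}.} Except with probability $3\delta/4+o(1)$, no kink passes $\gamma$ before time $S$, and $\eta=\tilde\eta$ on $[-W,W]$ from then until time $1$. By Lemma \ref{lem:extreme} and \eqref{eq:L}, the kinks of $\tilde\eta$ stay below $L-1$ except with probability $\frac18+o(1)$. By {\bf (L1)}, a first visit of a kink of $\eta$ to $[L,\infty)$ would take place in $[L,L+1]$. We may assume that $W>L+1$, so no such visit occurs. Finally, $3\delta/4+\frac18<\frac12$.

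\emph{Proof of {\bf (G3)} and {\bf (G4)}.} Except with probability $\delta/2+o(1)$, the kinks in $[-W,W]$ at time $1$ belong to the groups that follow the particles of $\cA_{1-S}$. By Markov's inequality there are more than $AW$ particles with probability at most $C_1/A\le\delta/8$. This proves {\bf (G3)}. A particle lies in $[-2\kappa,2\kappa]$ with probability at most $\frac14$, which proves {\bf (G4)}.

\emph{Proof of {\bf (G5)}.} Put $S:=m\lambda^2$ if $S$ does not exist. By Lemma \ref{lem:extreme}, the leftmost kink of $\tilde\eta$ at the final time is at least $\Xi-o(1)$, where
\[
	\Xi:=-\gamma+\sigma B_{1-S}+\mu^\circ(1-S),
\]
provided that no kink has passed $-\gamma$ before time $S$. If $W$ is large, then no kink of $\tilde\eta$ visits $(-\infty,-W/2]$, except with probability $\delta/4+o(1)$. When this holds and $\eta=\tilde\eta$ on $[-W,W]$, no kink of $\eta$ visits that half-line either. Therefore $Z\wedge W\ge\Xi\wedge W-o(1)$ outside an event of probability $\delta+o(1)$.

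We have already proved {\bf (G2)}. Hence Lemma \ref{lem:edge} bounds the second moment of the negative part of $Z$ in terms of $L$ alone. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:drift}
	\E[Z\wedge W]\ge\mu^\circ-\gamma-2m\lambda^2-C_0\sqrt\delta-\E(\Xi-W)^+-o(1),
\end{equation}
where $C_0$ depends only on $(\sigma,L)$. By \eqref{eq:lambda}, the right-hand side is at least $\mu^\circ-b/4-o(1)$ when $W$ is large. Combine this with \eqref{eq:medians} to finish. The mirror images are proved in the same way.\qed

\section{A Random Walk Argument}\label{sec:walk}

We return to lattice units. Our aim is to show that {\bf (G1)} on all lower scales makes a sequence Brownian.

\subsection{An associated chain}

Let $\zeta$ denote the first time at which a cluster is resolved. The \emph{extent} of its evolution, in a given frame, is
\[
	\rho:=\max\Big\{\sqrt\zeta,\ \sup_{t\le\zeta}\max_{x\in\partial\eta_t}|x|\Big\}.
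\]

\begin{lemma}\label{lem:chain}
Let $\ell\ge4R$ and $r\le\infty$. Suppose {\bf (G1)} holds in frame $u$ at all scales in $[\ell,r)$. If a cluster has its kinks in $[-s,s]$, for a scale $s\ge\ell$, then
\[
	\P\{\rho>y\}\le(2Ks/y)^\chi\qquad\text{for all finite $y\le r$}.
\]
Here $\chi=5/2$ for an odd cluster, and $\chi=1/\log_2K$ for an even one.
\end{lemma}

\begin{proof}
Say that the chain is at level $j$ when the kinks are known to lie in $[-K^js,K^js]$. It starts at level $0$. At level $j$ we discard all other information about the cluster, and run it until it is resolved or until the stopping time in {\bf (G1)} at scale $K^js$. If it is resolved, then the chain is killed. Otherwise {\bf (L1)} shows that the kinks lie within $K^{j+1}s/2+R\le K^{j+1}s$ of the origin, and the chain moves to level $j+1$.

Given the past, the chain moves up with probability at most $K^{-\chi}$. It is therefore dominated by the walk that steps up with probability $K^{-\chi}$ and is killed otherwise, and it reaches level $j$ with probability at most $K^{-\chi j}$. If it is killed before level $j$, then $\rho\le2K^js$. Take the largest $j$ with $2K^js\le y$. This uses only scales below $r$. If there is no such $j\ge0$, then the claim is trivial.
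\end{proof}

\subsection{The motion of one kink}

Start from a single kink at the origin. A \emph{cycle} consists of the wait for the first flip, followed by the evolution until there is again a single kink. Successive cycles are independent and identically distributed, up to translation. Let $\tau$ be the duration of a cycle and $Y$ its displacement in frame $u$. Let $\rho$ now denote the larger of $\sqrt\tau$ and the greatest distance of a kink from the origin during the cycle. Thus $|Y|\le\rho$ and $\tau\le\rho^2$.

The initial wait is exponential, with a rate between $p(1)$ and $4R$. After it, all kinks are within distance $R$ of the position of the original one. So if $|u|\le1$, then the hypothesis of Lemma \ref{lem:chain} implies that
\begin{equation}\label{eq:cycle}
	\P\{\rho>y\}\le Cy^{-5/2}\qquad\text{for all finite $y\le r$},
\end{equation}
where $C$ depends only on $(p,R,\ell)$.

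\begin{lemma}\label{lem:induct}
Fix $\ell\ge4R$. Suppose $\eps(c_n)\to0$, $r_n\to\infty$, $u_n\in I_{r_n/2}$, and $u_n\to0$. If {\bf (G1)}--{\bf (G3)} hold in frame $u_n$ at all scales in $[\ell,r_n)$, then a subsequence of $(c_n,r_n,u_n)$ is Brownian.
\end{lemma}

\begin{proof}
Property {\bf (B3)} is part of the hypothesis, and {\bf (B1)} follows from Lemma \ref{lem:chain}. It remains to prove {\bf (B2)} for a given orientation.

In time $O(r_n^2)$ there are $O(r_n^2)$ cycles, with probability tending to one. By \eqref{eq:cycle}, one of them has $\rho>r_n^{9/10}/2$ with probability $O(r_n^{2-9/4})=o(1)$. We may therefore replace the law of a cycle by its law conditioned on $\rho\le r_n^{9/10}/2$. This already proves the bound on the distance between the extreme kinks. Under the conditioned laws, $\E\rho^{9/4}$ is bounded in $n$.

A cycle of the voter model involves finitely many flips, by {\bf (V2)}. Since $\eps(c_n)\to0$ and $u_n\to0$, the pair $(\tau,Y)$ converges in law to the corresponding pair $(\tau_0,Y_0)$ of the voter model in frame $0$. The variables $\tau$ and $Y^2$ are uniformly integrable, and $Y_0$ is symmetric. Hence
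\[
	\E\tau\to\E\tau_0<\infty\qquad\text{and}\qquad{\rm Var}(Y)\to\E Y_0^2<\infty.
\]
The renewal central limit theorem for the voter model, compared with {\bf (V3)}, shows that $\E Y_0^2/\E\tau_0=\sigma^2$.

Let $\nu(t)$ be the number of cycles completed by time $tr_n^2$. Then $\nu(t)/r_n^2\to t/\E\tau_0$ in probability, locally uniformly. The position of any kink at that time, divided by $r_n$, equals
\[
	\frac1{r_n}\sum_{i\le\nu(t)}(Y_i-\E Y)+\frac{\nu(t)}{r_n^2}\,r_n\E Y+o(1).
\]
By the invariance principle for triangular arrays, the first term converges to $\sigma B_t$. Since $u_n\in I_{r_n/2}$, the position of the leftmost kink at $t=\frac14$ has a bounded median in these units. Hence $r_n\E Y$ is bounded. Pass to a subsequence along which it converges for both orientations to obtain {\bf (B2)}.
\end{proof}

\subsection{The first scales}

\begin{lemma}\label{lem:base}
There exists a scale $\ell\ge4R$ with the following property. For every scale $r\ge\ell$, if $\eps(c)$ is small enough, depending on $r$, then $r$ is good and $0\in I_r\cap I_{r/2}$.
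\end{lemma}

\begin{proof}
Otherwise the conclusion fails for some $r_n\to\infty$ and some $c_n$ with $\eps(c_n)\le r_n^{-10}$. Run the process and the voter model with the same clocks and marks. With probability tending to one, no mark in $[-r_n^3,r_n^3]\times[0,r_n^{5/2}]$ falls within $\eps(c_n)$ of one of the finitely many values of the voter rate. By {\bf (L1)}, the two processes then agree on $[-r_n^3/2,r_n^3/2]$ during that period, with probability tending to one. We may thus treat the process as the voter model.

By {\bf (V3)}, $r_nv^\pm_{r_n}\to0$ and $r_nv^\pm_{r_n/2}\to0$. Hence \eqref{eq:vel} holds and $0\in I_{r_n}\cap I_{r_n/2}$ for large $n$. So one of {\bf (G1)}--{\bf (G5)} must fail in some frame $u_n\in I_{r_n/2}$. We have $|r_nu_n|\le2b+o(1)$, and may assume that $r_nu_n$ converges. We show that the sequence is Brownian, which contradicts Proposition \ref{pr:step}.

Property {\bf (B2)} follows from {\bf (V2)} and {\bf (V3)}. For the rest, construct the voter model from its usual arrows. If the initial configuration is constant to the right of a point, then its kinks never pass the rightmost kink of the process that starts from a single kink at that point. Thus {\bf (V3)} and \eqref{eq:L} give {\bf (G2)} at scale $\theta r_n$. Property {\bf (G3)} at that scale follows from Markov's inequality and the choice of $A$. This proves {\bf (B3)}.

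Finally, let the initial kinks lie in $[-s_n,s_n]$, where $1\le s_n=o(r_n)$. Choose $t_n$ with $s_n^2\ll t_n\ll r_n^2$. By {\bf (V1)}, with probability tending to one the individuals in $[-s_n,s_n]$ have no descendants at time $t_n$. From then on the configuration is either constant or equal to the process that starts from a single kink at the origin. In the second case it is resolved after a further tight amount of time, by {\bf (V2)}. The comparison in the preceding paragraph shows that the kinks stay within $o(r_n)$ of the origin in the meantime. This proves {\bf (B1)}.
\end{proof}

\subsection{Proof of Proposition \ref{pr:key}}

Take $\ell$ from Lemma \ref{lem:base}. If the proposition is false, then there are rates $c_n$ with $\eps(c_n)\to0$ for which some finite scale in $[\ell,r_*]$ is not good. Let $r_n$ be the smallest such scale. Lemma \ref{lem:base} shows that $r_n\to\infty$.

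Since $r_n\le r_*$, the interval $I_{r_n/2}$ is not empty. Choose $u_n$ in it such that \eqref{eq:vel} or one of {\bf (G1)}--{\bf (G5)} fails at scale $r_n$ in frame $u_n$. By \eqref{eq:nested}, $u_n\in I_s$ for every scale $s\in[\ell/2,r_n/2]$. Hence {\bf (G1)}--{\bf (G3)} hold in frame $u_n$ at all scales in $[\ell,r_n)$.

For each fixed scale $s\ge\ell$ and all large $n$, the interval $I_s$ contains both $0$ and $u_n$, and has length at most $2b/s$. Therefore $u_n\to0$. By Lemma \ref{lem:induct} a subsequence is Brownian, and Proposition \ref{pr:step} contradicts the choice of $u_n$.\qed

\section{Proofs of Theorems \ref{th:inv} and \ref{th:phases}}\label{sec:proofs}

Fix rates with $\eps(c)\le\eps_0$, where $\eps_0$ comes from Proposition \ref{pr:key}.

\subsection{The case $r_*=\infty$}

The intervals $I_r$ are nested, compact, and not empty. They have a common point $u$, and $|u|\le2b/\ell\le1$. In frame $u$, properties {\bf (G1)}--{\bf (G5)} hold at all scales $r\ge\ell$.

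Lemma \ref{lem:chain} shows that every even cluster is resolved, which is part 1(a) of Theorem \ref{th:phases}. By \eqref{eq:cycle}, $\E\rho^2<\infty$ for a cycle. Thus $\E\tau<\infty$, and the process that starts from a single kink is positive recurrent modulo translations. This proves part 2 of Theorem \ref{th:inv}.

The law of large numbers gives $v_r^\pm\to u+\E Y/\E\tau$, whereas $|v_r^\pm-u|\le b/r$. Hence $\E Y=0$ for both orientations. The largest extent among $n$ cycles is $o(\sqrt n)$ in probability. Part 1(c) now follows from the renewal invariance principle.

Let $q(t)$ be the supremum in part 1(b). It is nonincreasing, by the Markov property. Take scales $r\ge s\ge\ell$, and center the frame so that its origin at time $r^2+s^2$ is the point $\frac12$. By {\bf (G4)}, with probability at least $\frac12$ there is no kink in $[-\kappa r,\kappa r]$ at time $r^2$. On that event we apply part 2 of Lemma \ref{lem:edge} at scale $s$. On its complement we use the definition of $q$. This gives
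\[
	q(r^2+s^2)\le8\cdot2^{-\kappa r/((L+1)s)}+\tfrac12q(s^2).
\]
Let $r\to\infty$ and then $s\to\infty$ to see that $q(\infty)=0$. This proves part 1(b). It also shows that an invariant measure is concentrated on configurations without kinks, which is part 1 of Theorem \ref{th:inv}.

\subsection{The case $r_*<\infty$}

Write $r=r_*$. Since $I_r$ is empty, $|v_r^+-v_r^-|>2b/r$. We suppose that $v_r^+>v_r^-$; otherwise exchange the two types. Choose $\alpha$ and $\beta$ such that
\[
	v_r^-+\frac b{2r}<\alpha<\beta<v_r^+-\frac b{2r}.
\]
From now on we work in frame $0$, and constants may depend on $c$.

\begin{lemma}\label{lem:half}
If $\eta_0=1$ on $(-\infty,0)$, then except with probability $C\e^{-d/C}$ we have $\eta_t=1$ on $(-\infty,\beta t-d]$ for all $t\ge0$. If $\eta_0=1$ on $(0,\infty)$, then the same is true with the half-lines $[\alpha t+d,\infty)$.
\end{lemma}

\begin{proof}
Take $u\in I_{r/2}$ and put $W':=Wr+ur^2$. Let $z_0:=0$, and let $z_{j+1}$ be the smaller of $z_j+W'$ and the leftmost kink at time $(j+1)r^2$. The configuration at time $jr^2$ equals $1$ to the left of $z_j$. By {\bf (G5)}, there exists $\beta'>\beta$ such that
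\begin{equation}\label{eq:crit}
	\E\left[z_{j+1}-z_j\mid\eta_t,\ t\le jr^2\right]\ge\beta'r^2\qquad\text{for all $j\ge0$}.
\end{equation}
The increments are bounded above, and by {\bf (L1)} they have uniformly exponential lower tails. Fix $\beta''\in(\beta,\beta')$. Then $\exp\{-\theta(z_j-\beta''jr^2)\}$ is a supermartingale for some $\theta>0$. Hence $z_j\ge\beta''jr^2-d/2$ for all $j$, except with probability $\e^{-\theta d/2}$.

By {\bf (L1)}, the probability that the kinks lose a further distance $d/2+(\beta''-\beta)jr^2-|\beta|r^2$ during the $j$th period is at most $C\e^{-(d+j)/C}$. Sum over $j$ to obtain the first assertion. The second is its mirror image.
\end{proof}

Cut the configuration at the origin, and use Lemma \ref{lem:half} and {\bf (L2)}, to obtain \eqref{eq:cone}.

We will also need a way to produce long blocks of ones. If $\eta_0(x)=1$, then for every integer $d\ge1$,
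\begin{equation}\label{eq:seed}
	\P\{\eta_1=1\text{ on }[x-d,x+d]\}\ge\e^{-Cd^2}.
\end{equation}
Indeed, it suffices that the ones in that interval do not ring, and that the zeros ring once each, in order of distance from $x$, with marks below $p(1)/2$. This event involves only the clocks in $[x-d,x+d]$.

\begin{proof}[Completion of the proof of Theorem \ref{th:phases}]
Let the law of $\eta_0$ be as in part 2(b). Almost surely there are infinitely many ones, so by \eqref{eq:seed} the configuration $\eta_1$ contains blocks of ones of radius $d$. The distance from a given site to the nearest center of such a block has a law that does not depend on the site. Apply \eqref{eq:cone} to the block nearest to $-\frac12(\alpha+\beta)(t-1)$. This shows that $\liminf_{t\to\infty}\P\{\eta_t(0)=1\}\ge1-C\e^{-d/C}$. Let $d\to\infty$ to obtain part 2(b).

Part 1(a) is incompatible with \eqref{eq:cone} and with its analogue for zeros. Part 2(b) is incompatible with its analogue for zeros, as one sees by starting from a product measure. So exactly one phase occurs.

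Finally, by {\bf (L1)}, the expectation in \eqref{eq:crit} depends continuously on the rates, uniformly in the configuration, when $r$ and $W'$ are held fixed. Thus Lemma \ref{lem:half} remains true for nearby rates, and phases 2 and 3 are open.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem \ref{th:inv}]
By reflection we may assume that the ones initially occupy the sites $x\le0$. Let $F_t$ be the rightmost site of type one. Increase $V$ if necessary so that $V\ge|\alpha|+|\beta|$, and put
\[
	\theta:=\frac{\beta-\alpha}{20V},\qquad a_j:=(1+\theta)^j,\qquad d_j:=\lceil j^{1/3}\rceil.
\]
Fix a large $j_0$ and a time $t\ge a_{j_0+1}$. Let $J$ be the largest index with $a_{J+1}\le t$.

For $j_0\le j\le J$, let $s_j$ be the first integer with $[s_j-1,s_j]\subset[t-a_{j+1},t-a_j]$ such that $\eta_{s_j}$ equals $1$ within distance $d_j$ of $x_j:=F_{s_j-1}$. By \eqref{eq:seed}, \eqref{eq:cone}, {\bf (L1)}, and Lemma \ref{lem:half}, all of the following hold outside an event whose probability tends to zero as $j_0\to\infty$, uniformly in $t$:
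\begin{compactenum}
	\item Every $s_j$ exists, and $\eta_t=1$ on $H_j:=x_j+[\alpha(t-s_j),\beta(t-s_j)]$;
	\item $\eta_t=1$ on $H_{J+1}:=(-\infty,\beta t-V\theta a_J]$;
	\item For each $j$, the process $F$ increases by at most $4V\theta a_j$ between any two nonnegative integer times in $[t-a_{j+2},t-a_j]$; and
	\item $F$ increases by at most $2Va_{j_0+1}$ between any integer time in $[t-a_{j_0+1},t]$ and time $t$.
\end{compactenum}
Here we have used that $a_{j+2}-a_j\le3\theta a_j$, and that both $\exp\{-(\theta a_j-2)\e^{-Cd_j^2}\}$ and $\e^{-d_j/C}$ are summable in $j$.

Put $s_{J+1}:=x_{J+1}:=0$. The left endpoint of $H_j$, minus the right endpoint of $H_{j+1}$, is at most
\[
	x_j-x_{j+1}+|\beta|(s_j-s_{j+1})-(\beta-\alpha)(t-s_j)+V\theta a_j\le8V\theta a_j-(\beta-\alpha)a_j<0.
\]
By downward induction on $j$, every site to the left of the right endpoint of $H_{j_0}$ has type one at time $t$. That endpoint is at least $x_{j_0}-Va_{j_0+1}$, and $F_t\le x_{j_0}+2Va_{j_0+1}$. So the diameter of $\partial\eta_t$ is at most $3Va_{j_0+1}+1$. Bounded times are covered by {\bf (L1)}.
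\end{proof}

\begin{proof}[Proof of part 1 of Theorem \ref{th:inv}]
By the Krein--Milman theorem it suffices to rule out an extremal invariant measure $\pi$ other than $\delta_{\bm0}$ and $\delta_{\bm1}$. The stationary process with marginal $\pi$ is ergodic in time, and some point $y$ is a kink with positive probability. By the ergodic theorem, for every $\theta>0$,
\begin{equation}\label{eq:freq}
	\text{a.s.\ for all large $T$, the point $y$ is a kink at some time in $[T,(1+\theta)T]$.}
\end{equation}
Reflect space if necessary, and increase $\alpha$, so that $0<\alpha<\beta$. Fix $d>4R$ so large that the error terms in \eqref{eq:cone} and Lemma \ref{lem:half} are less than $\frac14$.

Suppose that $\eta_0$ has ones arbitrarily far to the left. Then, by \eqref{eq:seed}, $\eta_1$ almost surely has blocks of ones of radius $d$ arbitrarily far to the left. By Fatou's lemma, with probability at least $\frac12$ the event in \eqref{eq:cone} occurs for infinitely many of them. Such a block at $-x$ keeps $y$ free of kinks from time $x/\beta+O(1)$ until time $x/\alpha+O(1)$. This contradicts \eqref{eq:freq}. Hence there is a leftmost one, $\pi$-almost surely. By the ergodic theorem it spends a positive fraction of the time in some fixed bounded interval.

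On the other hand, with positive probability the leftmost one of $\eta_1$ is the left end of a block of ones of radius $2d$. To see this, argue as for \eqref{eq:seed}, and require also that the $R$ sites to the left of the leftmost one do not ring. Cut the configuration at the center of the block. By Lemma \ref{lem:half} and {\bf (L2)}, with positive probability the leftmost kink then coincides forever with that of a process which starts from a single kink.

The latter process is a Markov chain on a countable set of clusters. Any odd cluster can be turned into a single kink at any prescribed position with positive probability, so this set is one communicating class and is invariant under shifts. An invariant probability measure for the chain would be unique and hence shift invariant, which is impossible. Therefore the probability of every finite set of clusters tends to zero. Since the diameters are tight, the probability that the leftmost kink lies in a given bounded interval tends to zero as well. This contradicts the positive fraction found above.
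\end{proof}

\appendix
\section{Appendix: Some technical results}

Start finitely many particles at distinct points of $\R$, with alternating orientations. A particle with orientation $\pm$ moves as an independent copy of $\sigma B_t+\mu^\pm t$, and two particles disappear when they meet. Let $\cA_t$ be the set of particles at time $t$. Throughout, $|\mu^\pm|\le2$.

\subsection{The extreme particles}

\begin{lemma}\label{lem:extreme}
Suppose the rightmost particle starts at $x$ with orientation $\circ$. There is a Brownian motion $B$ such that $\cA_t\subset(-\infty,x+\sigma B_t+\mu^\circ t]$ for all $t\ge0$. The mirror image also holds.
\end{lemma}

\begin{proof}
Neighbors disappear in pairs, so the rightmost particle always has orientation $\circ$. When it disappears, its successor lies to its left. Concatenate the Brownian increments of the successive rightmost particles, and continue with independent increments if no particle is left.
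\end{proof}

\subsection{A density bound}

\begin{lemma}\label{lem:density}
If the particles start in $[-w,w]$, where $w\ge1$, then $\E|\cA_t|\le Cw/\sqrt t$ for $0<t\le1$. The constant depends only on $\sigma$.
\end{lemma}

\begin{proof}
Let $n(t):=\E|\cA_t|$ and $0<s\le1$. If there are $k$ particles with diameter $D$, then we can select at least $(k-1-D/\sqrt s)/2$ disjoint pairs of neighbors at distance at most $\sqrt s$. The two paths of such a pair meet within time $s$ with probability at least $2a$, where $a=a(\sigma)>0$. In that case at least one of the two particles disappears. By Lemma \ref{lem:extreme}, $\E D\le Cw$ up to time $1$. Hence
\[
	n(t+s)\le(1-a)\,n(t)+Cw/\sqrt s\qquad\text{for $t\le1$}.
\]
Choose $\theta\in(0,1)$ with $(1-a)/\sqrt\theta<1$, and iterate this bound along the times $t\theta^j$. The function $n$ is bounded by the initial number of particles, so the remainder tends to zero. The resulting series is at most $Cw/\sqrt t$.
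\end{proof}

\subsection{The probability that three particles survive}

\begin{lemma}\label{lem:three}
There exist a scale $K\ge64$ and a number $b\in(0,1)$ with the following property. Suppose $|\mu^\pm|\le2b$ and the particles start in $[-2,2]$. Consider the event that more than one particle is alive at time $K^{11/6}$, or that a particle leaves $[-K/4,K/4]$ before that time. Its probability is at most $K^{-5/2}/2$ if the initial number of particles is odd, and at most $\frac14$ if that number is even.
\end{lemma}

\begin{proof}
First let $\mu^\pm=0$, and put $t:=K^{11/6}$. We use the standard construction of $\cA$ from coalescing Brownian motions that start at the same points $x_1<\cdots<x_k$: the annihilating particles are the coalescence classes of odd size.

Two paths at initial distance $x$ have not met by time $t$ with probability $\phi(x):=\P\{|\sigma B_{2t}|<x\}$. Let $Q$ be the number of classes at time $t$. Then $\P\{Q\ge2\}\le\phi(4)\le Ct^{-1/2}$. The classes are ordered and $\phi$ is concave, so
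\begin{align*}
	\P\{Q\ge3\}\le\E(Q-2)^+&=\sum_{i=1}^{k-1}\phi(x_{i+1}-x_i)-\phi(x_k-x_1)\\
	&\le\phi'(0)(x_k-x_1)-\phi(x_k-x_1)\le Ct^{-3/2}=CK^{-11/4}.
\end{align*}
An odd system with more than one particle has $Q\ge3$, and an even one has $Q\ge2$. By Lemma \ref{lem:extreme}, a particle leaves $[-K/4,K/4]$ by time $t$ with probability at most $C\exp(-K^{1/6}/C)$. So we can choose $K$ such that the asserted bounds hold with a factor of two to spare.

Now let $|\mu^\pm|\le2b$. By Girsanov's theorem, the relative entropy up to time $t$ of the system without drift, with respect to the system with drift, is at most
\[
	\frac{2b^2}{\sigma^2}\int_0^t\E|\cA_s|\,\d s,
\]
where the expectation refers to the system without drift. The number of particles never increases, so Lemma \ref{lem:density} bounds the integral in terms of $K$ and $\sigma$, uniformly in $k$. By Pinsker's inequality, the two laws are within $K^{-5/2}/4$ in total variation when $b$ is small enough.
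\end{proof}

\end{document}
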